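\documentclass{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{condition}{Condition}
\newenvironment{remark}{\par\smallskip$\triangleleft$\,\,{\bf Remark:}}{$\triangleright$\par\smallskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\numberwithin{equation}{section}

\title[A gluing method for log-gases]{A gluing method for log-gases: bulk universality in total variation and on the macroscopic scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the eigenvalues of a $\beta$-ensemble of size $N$ are universal $o(N)$ at a time, and in total variation. Let $\beta>0$, and let the external field be smooth, not necessarily analytic, with a regular equilibrium measure supported on one interval. Then the law of the unfolded eigenvalues in any bulk window containing $o(N)$ of them is asymptotically that of the $\Sine$ process, in total variation. The size $o(N)$ is optimal. On bulk windows containing any fixed fraction of the spectrum, the law is mutually contiguous with those of $\Sine$ and of the circular ensemble. As an application we determine, up to an error that is bounded in probability, the maxima in the bulk of the logarithm of the characteristic polynomial and of the centered counting function. This confirms the term $-\frac34\log\log N$ predicted by Fyodorov, Hiary, Keating and Simm. The method consists in gluing two different log-gases along a slowly varying cut-off function.
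\end{abstract}

\maketitle

\section{Introduction}
Let $V$ be a real function on $\R$ (the \emph{external field}) and let $\beta>0$. The associated \emph{$\beta$-ensemble} is the probability measure
\begin{equation}\label{eq:ens}
\frac{1}{Z_N}\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_{j=1}^N e^{-\beta NV(\lambda_j)/2}\,d\lambda_j,\qquad \lambda_1<\dots<\lambda_N.
\end{equation}
For $\beta=2$ this is the law of the eigenvalues of a unitary invariant random Hermitian matrix, and it is described by the polynomials orthogonal with respect to the varying weight $e^{-NV}$. We shall compare it with the \emph{circular ensemble} of $M$ points, which has density proportional to
\begin{equation}\label{eq:circ}
\prod_{i<j}\left|\sin\frac{\pi(x_i-x_j)}{M}\right|^\beta,\qquad 0\le x_1<\dots<x_M<M,
\end{equation}
and which we extend to $\R$ with period $M$. As $M\to\infty$ this converges in law to a stationary point process of unit density \cite{KS}. The limit is the $\Sine$ process of \cite{VV}, see \cite{Nakano}. For $\beta=2$ it is the determinantal process with the sine kernel.

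Bulk universality is the assertion that a bounded number of neighboring eigenvalues, rescaled to unit mean spacing, behave like $\Sine$ whatever $V$ may be. It gives no information on a statistic that involves a growing number of eigenvalues, and such statistics have had to be studied one at a time. Our aim is to find out how much of the spectrum is universal. We show that \emph{every} statistic of $o(N)$ consecutive bulk eigenvalues has the same asymptotic law as for $\Sine$. We also show that \emph{every} property of the bulk as a whole that holds with probability tending to one for $\Sine$, or for the circular ensemble, holds with probability tending to one for \eqref{eq:ens}, and conversely.

\subsection{Universality in random matrix theory}

\subsubsection{Bounded windows}
For $\beta=2$, bulk universality was proved in \cite{PS} for fields with finitely many derivatives, and in \cite{DKMVZ} for analytic fields by Riemann-Hilbert methods. McLaughlin and Miller \cite{MM} removed analyticity from the Riemann-Hilbert approach with their $\overline\partial$ steepest descent method, and Levin and Lubinsky \cite{LL} obtained the sine kernel under very weak hypotheses by another route. For general $\beta$, universality is due to Bourgade, Erd\H{o}s and Yau \cite{BEY1,BEY2}, with other proofs by Shcherbina \cite{Sh} and by Bekerman, Figalli and Guionnet \cite{BFG}. Recent work characterizes the limit through loop equations \cite{BH} or through the Dobrushin-Lanford-Ruelle equations \cite{As,CL}, and shows that it is tail trivial \cite{AS}. The convergence to $\Sine$ in these works concerns windows containing a bounded number of eigenvalues.

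\subsubsection{Growing windows and extreme values}
For circular ensembles there are comparisons on growing windows. Meckes and Meckes \cite{Meckes} compare the numbers of points in mesoscopic sets for $\beta=2$. Valk\'o and Vir\'ag \cite{VV2} couple the circular ensemble with $\Sine$ so that a small power of $M$ of the points are close. On the line, the change of variables of \cite{Sh} and the approximate transport maps of \cite{BFG} relate two ensembles of the form \eqref{eq:ens} globally. These two works are the closest to ours, but they do not reach the circle or the $\Sine$ process on large windows.

The distinction matters, because much more is known on the circle than on the line. Put
\begin{equation}
m_N:=\sqrt{\frac2\beta}\left(\log N-\frac34\log\log N\right).
\end{equation}
Fyodorov, Hiary and Keating \cite{FHK} predicted, for $\beta=2$, that the maximum of the logarithm of the characteristic polynomial of the circular ensemble is $m_N+\mathcal O(1)$. This was proved for all $\beta$ by Chhaibi, Madaule and Najnudel \cite{CMN}, and the limit law was found by Paquette and Zeitouni \cite{PZ}. Fyodorov and Simm \cite{FS} made the corresponding prediction for the Gaussian Unitary Ensemble. On the line the leading term was obtained in \cite{LP,CFLW} for $\beta=2$ and in \cite{BLZ} for all $\beta$. As far as we know, the second term had not been established even in the Gaussian case.

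\subsection{Essence of the gluing method}
Let $x=(x_i)$ and $y=(y_i)$ be ordered configurations of two different gases. To compare their laws we would like to replace the middle of $x$ by the middle of $y$ at a bounded cost in energy. A sharp cut will not do, because every dyadic scale contributes to the interaction across the cut. We therefore choose slowly varying numbers $\chi_i\in[0,1]$, equal to $1$ in the middle and to $0$ far away, and set
\begin{equation}\label{eq:z}
w_i:=y_i-x_i,\qquad z_i:=x_i+\chi_iw_i,\qquad z_i':=y_i-\chi_iw_i.
\end{equation}
The map $(x,y)\mapsto(z,z')$ is degenerate if some $\chi_i=\frac12$. It can nevertheless be used as though it preserved volume.

\begin{lemma}\label{lem:four}
Fix $\chi_1,\dots,\chi_n\in[0,1]$. Suppose that nonnegative Borel functions on $\R^n$ satisfy $f_1(x)f_2(y)\le f_3(z)f_4(z')$ for all $x,y$. Then $\int f_1\int f_2\le\int f_3\int f_4$.
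\end{lemma}
\begin{proof}
Let $n=1$. By truncation we may assume that $\int f_1$ and $\int f_2$ are finite and positive. Let $x(\tau)$ and $y(\tau)$, $0<\tau<1$, be the quantile functions of the normalized densities. They are increasing, and $f_1(x)\dot x=\int f_1$ and $f_2(y)\dot y=\int f_2$ almost everywhere. The corresponding $z(\tau)$ and $z'(\tau)$ are increasing, and $\dot z\dot z'\ge\dot x\dot y$ by the inequality of the arithmetic and geometric means. Hence
\[
\int f_3\int f_4\ge\int_0^1f_3(z)\dot z\,d\tau\int_0^1f_4(z')\dot z'\,d\tau\ge\left(\int_0^1\sqrt{f_1(x)\dot x\,f_2(y)\dot y}\,d\tau\right)^2=\int f_1\int f_2 .
\]
For $n>1$, this case shows that the four integrals over the last coordinate satisfy the hypothesis in dimension $n-1$, and we conclude by induction.
\end{proof}

The cost in energy is governed by an algebraic identity. Write $\chi_i=\sin^2\theta_i$. Expanding both sides, one finds
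\begin{equation}\label{eq:key}
(z_j-z_i)(z'_j-z'_i)=(x_j-x_i)(y_j-y_i)+\tfrac14\left(w_j\sin2\theta_j-w_i\sin2\theta_i\right)^2-w_iw_j\sin^2(\theta_i-\theta_j).
\end{equation}
The square contains the microscopic roughness of the two configurations, and it has the favorable sign. Suppose that $\theta_i=\theta(i/N)$ with $\theta$ smooth, and that both configurations have unit mean spacing. After division by $(x_j-x_i)(y_j-y_i)\approx(j-i)^2$, the last term produces a quadratic form in $w$ with the \emph{smooth} kernel
\begin{equation}\label{eq:k}
k_\theta(s,t):=\frac{\sin^2(\theta(s)-\theta(t))}{(s-t)^2}.
\end{equation}
This form sees only macroscopic averages of $w$, and these are of order one. So the cost is bounded, which gives contiguity. If the window is small, the transition of $\theta$ can be spread over many scales. The cost then tends to zero, which gives convergence in total variation.

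Lemma~\ref{lem:four} is a variant of the Pr\'ekopa-Leindler inequality; for four-function inequalities of this kind see \cite{CM}. The identity \eqref{eq:key} is a relative of the IMS localization formula. Convexity of the logarithmic energy under linear interpolation of labeled points was exploited by Erbar, Huesmann and Lebl\'e \cite{EHL}. Spreading a deformation over many scales is the device behind theorems of Mermin-Wagner type, see \cite{FP}.

\subsection{The equilibrium measure and associated quantities}
The equilibrium measure $\mu$ is the probability measure minimizing $\iint\log|x-y|^{-1}d\mu(x)\,d\mu(y)+\int V\,d\mu$. It is characterized by the condition
\begin{equation}\label{eq:EL}
\tfrac12V(x)-\int\log|x-y|\,d\mu(y)\ge \text{const},\quad\text{with equality on the support of $\mu$.}
\end{equation}
For a smooth function $f$ and an interval $[a,b]$ let
\begin{equation}\label{eq:T}
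Tf(x):=\frac1{\pi^2}\int_a^b\frac{f(x)-f(y)}{x-y}\,\frac{dy}{\sqrt{(y-a)(b-y)}} .
\end{equation}
If $V$ is smooth and the support of $\mu$ is $[a,b]$, then
\begin{equation}\label{eq:r}
d\mu(x)=r(x)\sqrt{(x-a)(b-x)}\,dx,\qquad r:=\tfrac12TV',\qquad\int_a^b\frac{V'(y)\,dy}{\sqrt{(y-a)(b-y)}}=0;
\end{equation}
see for instance the Appendix of \cite{MM}. We write $F(x):=\mu((-\infty,x])$. The \emph{unfolded eigenvalues} are the points $x_j:=NF(\lambda_j)$ of $[0,N]$.

\subsection{Assumptions on the external field $V$}
\setcounter{condition}{-1}
\begin{condition}[Smoothness and growth]
The field $V$ is of class $C^\infty$ and $V''$ is bounded below. For some $\epsilon>0$ we have $V(x)>(2+\epsilon)\log(1+|x|)$ when $|x|$ is large.
\end{condition}
\begin{condition}[Support]
The support of $\mu$ is a single interval $[a,b]$.
\end{condition}
\begin{condition}[Strict inequalities]
We have $r>0$ on $[a,b]$, and the inequality in \eqref{eq:EL} is strict outside $[a,b]$.
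\end{condition}
These conditions are in force throughout. They hold for every smooth $V$ with $V''>0$ that tends to $+\infty$ at $\pm\infty$. The proofs use only a fixed finite number of derivatives of $V$, but more than the two Lipschitz derivatives of \cite{MM}. The assumption of a single interval is used only for the a priori estimates proved in the Appendix.

\subsection{Statement of results}
Let $P_N$ be the law of the unfolded eigenvalues, $Q_M$ the law of the circular ensemble with $M$ points, and $Q_\infty$ the law of $\Sine$. For an interval $I\subset(0,1)$, let $\mathcal F(NI)$ be the $\sigma$-algebra generated by the points lying in $NI$.

\begin{theorem}[Universality in total variation]\label{thm:TV}
Let $\beta>0$. Let $I_N$ be intervals contained in a fixed compact subset of $(0,1)$, with $|I_N|\to0$. Then
\[
\lim_{N\to\infty}\ \sup_{A\in\mathcal F(NI_N)}|P_N(A)-Q_\infty(A)|=0 .
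\]
The same holds with $Q_N$ in place of $P_N$.
\end{theorem}

\begin{theorem}[Contiguity in the bulk]\label{thm:cont}
Let $\beta>0$ and let $I\subset(0,1)$ be a compact interval. For every $\delta>0$ there are $C$ and $N_0$ such that for $N\ge N_0$, for $N\le M\le\infty$, and for all $A\in\mathcal F(NI)$,
\[
P_N(A)\le C\,Q_M(A)+\delta\qquad\text{and}\qquad Q_M(A)\le C\,P_N(A)+\delta .
\]
\end{theorem}

\begin{remark}
The hypothesis $|I_N|\to0$ in Theorem~\ref{thm:TV} cannot be relaxed. Take the Gaussian ensemble with support $[-1,1]$. Its smooth linear statistics are asymptotically normal \cite{Joh}, and so are the corresponding statistics of $\Sine$ \cite{Leb}. Off the diagonal, the two limiting covariances have kernels that are the same constant multiple of
\[
\frac{1-xy}{(x-y)^2\sqrt{(1-x^2)(1-y^2)}}\qquad\text{and}\qquad\frac{F'(x)F'(y)}{(F(x)-F(y))^2}
\]
respectively. Subtract $(x-y)^{-2}$ and let $y\to x$. The first limit is positive. The second is one sixth of the Schwarzian derivative of $F$, which is negative. So the two laws can be distinguished on every window of length proportional to $N$.
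\end{remark}

The next result shows how these comparisons can be used.

\begin{theorem}[Extreme values]\label{thm:FHK}
Let $\beta>0$ and let $\mathcal I\subset(a,b)$ be a compact interval of positive length. Under \eqref{eq:ens}, each of the following three sequences of random variables is tight:
\begin{gather*}
\sup_{x\in\mathcal I}\Big(\sum_{j=1}^N\log|x-\lambda_j|-N\int\log|x-y|\,d\mu(y)\Big)-m_N,\\
\sup_{x\in\mathcal I}\ \pm\pi\Big(\#\{j:\lambda_j\le x\}-NF(x)\Big)-m_N .
\end{gather*}
\end{theorem}

We do not prove that these variables converge in law, and we do not treat the edges of the spectrum. All three theorems are deduced from the gluing inequality, Theorem~\ref{thm:glue} below.

\subsection{Notation}
We fix the parameters
\begin{equation}
\alpha:=\tfrac12\min(\beta,1),\qquad\rho:=N^{\alpha/20},\qquad\varepsilon_N:=\rho^2/N .
\end{equation}
We write $I\Subset I'$ if $I$ is a compact interval contained in the interior of the interval $I'$. The letter $\eta$ denotes a fixed smooth even function with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Constants $C$ may depend on $\beta$, on $V$, and on the intervals and the cut-off function $\omega$ fixed below. They never depend on $N$ or $M$, and limits as $N\to\infty$ are uniform in $M\ge N$.

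\section{Log-Gases on a Curve and A Priori Estimates}

\subsection{A common description of the ensembles}
A \emph{gas at scale $N$} is either the ensemble \eqref{eq:ens} or a circular ensemble with $M\ge N$ points. To each we attach a parametrization $G$, a background measure $\sigma$, and a potential $U$.
\begin{itemize}
\item For \eqref{eq:ens}, let $G:=F^{-1}$ on $(0,1)$, $\sigma:=N\mu$, and $U:=NV/2$.
\item For the circular ensemble, put $\ell:=M/N$, $G(s):=\frac{\ell}{2\pi}e^{2\pi is/\ell}$, and $\lambda_j:=G(x_j/N)$. Let $\sigma$ be $N$ times arclength on this circle, and let $U:=0$.
\end{itemize}
In both cases the points $\lambda_j$ have density proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_je^{-\beta U(\lambda_j)}$. The measure $\sigma$ pulls back under $G$ to $N\,ds$ on $(0,1)$, and
\begin{equation}\label{eq:balance}
U(G(s))=\int\log|G(s)-\lambda|\,d\sigma(\lambda)+\text{const},\qquad0<s<1.
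\end{equation}
We put $s_j:=x_j/N$ and $\nu(f):=\sum_jf(\lambda_j)-\int f\,d\sigma$.

\subsection{Labels}
Fix $J\Subset(0,1)$ so large that all the intervals under discussion lie in its interior. On the line the particles carry the labels $1,\dots,N$. On the circle we label the periodic configuration by the integers in increasing order, which leaves a shift to be chosen. Define the \emph{displacements} and the \emph{height function} by
\[
u_i:=x_i-i,\qquad h(s):=\#\text{(label of the last particle with $x_j\le Ns$)}-Ns,
\]
where the first term in $h$ is that label itself, and is $0$ on the line if there is no such particle. Fix a smooth probability density $\varphi_*$ with compact support in $(0,1)$, to the left of $J$. On the circle we choose the shift so that $\int h\varphi_*\,ds\in[0,1)$. We put $h^\circ:=h$ on the line. On the circle $h^\circ$ is $h$ minus its mean over a period.

Rearranging particles inside $NJ$ does not affect the choice of the shift. Hence both gases have the following Gibbs property. Let $\Lambda$ be a set of consecutive labels, and condition on all the other particles together with their labels. Suppose that the two neighbors of $\Lambda$ lie in $NJ$. Then $(x_i)_{i\in\Lambda}$ has density proportional to $e^{-\beta H}$ on the increasing configurations between those neighbors, where
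\begin{equation}\label{eq:H}
H:=-\sum_{i<j}\log|\lambda_i-\lambda_j|+\sum_jU(\lambda_j)-\frac1\beta\sum_{i\in\Lambda}\log|G'(s_i)| .
\end{equation}
On the circle, sums over particles run over one period.

\subsection{Cut-off functions and norms}
Fix intervals $J_0\Subset J_1\Subset J_2\Subset J_3\Subset J$. Fix a smooth function $\omega:\R\to[0,1]$ that equals $1$ near $J_2$ and is supported in the interior of $J_3$, and write $\omega_i:=\omega(i/N)$. For $s\in J_2$ define
\begin{equation}\label{eq:K}
W(s):=\int\omega(t)\log|s-t|\,dt,\qquad K(s,\lambda):=\log|G(s)-\lambda|-\omega(t)\log|s-t| .
\end{equation}
Here $\lambda=G(t)$, and the last term is omitted unless $\lambda\in G(J_3)$. The singularities cancel, so $K$ is smooth. The function $W$ is convex on $J_2$, because there
\begin{equation}\label{eq:convex}
W''(s)=\int_\R\frac{1-\omega(t)}{(s-t)^2}\,dt\ge0 .
\end{equation}

Fix a point $s_0$ in the interior of $J_0$. For a sequence $v=(v_i)$ and an integer $n\ge0$ let
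\begin{equation}\label{eq:norm}
\|v\|_n:=\sup_\varphi\frac1N\Big|\sum_iv_i\,\varphi(i/N)\Big| .
\end{equation}
The supremum is over smooth $\varphi$ supported in $J_3\cap[s_0-2^{1-n},s_0+2^{1-n}]$ with $|\varphi^{(p)}|\le2^{n(p+1)}$ for $0\le p\le5$. Thus $\|v\|_n$ measures the smooth averages of $v$ on the scale $2^{-n}$ near $s_0$. We abbreviate $\|v\|:=\|v\|_0$, which does not depend on $s_0$.

\subsection{A priori estimates}
\begin{lemma}\label{lem:apriori}
For each gas at scale $N$ there is an event $\Omega$, with $\Prob(\Omega)\to1$ as $N\to\infty$, that has the following properties for large $N$.

\noindent\textbf{Property 1: Rigidity.} On $\Omega$ we have $|u_i|\le\rho$ whenever $i/N\in J$.

\noindent\textbf{Property 2: Smooth statistics.} We have
\begin{equation}\label{eq:P2}
\E\Big[1_\Omega\Big(\|u\|^2+\|\nu(\partial_sK(s,\cdot))\|^2_{C^5(J_2)}\Big)\Big]\le C .
\end{equation}
For \eqref{eq:ens}, and for circular ensembles as long as $M/N$ stays bounded, the random variables $\sup_{s\in J_2}|\nu(K(s,\cdot))|$ and $\int h^\circ\omega\,ds$ are tight.

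\noindent\textbf{Property 3: Small scales.} For circular ensembles, $\E[1_\Omega\|u\|_n^2]\le C(n+1)$ for $N\ge N_0(n)$, where $C$ does not depend on $n$.
\end{lemma}
This lemma follows from known results by standard arguments. The proof is given in the Appendix.

\section{Splitting of the Energy}
From now on $\Lambda:=\{i:i/N\in J_1\}$, and we regard $H$ as a function of $(x_i)_{i\in\Lambda}$. In the spirit of \cite{Sh}, we write $H=H_0+R$, where
\begin{equation}\label{eq:H0}
H_0(x):=-\sum_{i<j}\omega_i\omega_j\log(x_j-x_i)+N\sum_{i\in\Lambda}W(x_i/N)
\end{equation}
is the same function for all gases. The remainder $R$ is all that distinguishes one gas from another.

\subsection{The remainder}
On $\Omega$ we define, for $s\in J_2$,
\begin{equation}\label{eq:Psi}
\Psi(s):=-\nu(\partial_sK(s,\cdot))+\sum_j\frac{\omega_j-\omega(s_j)}{s-s_j}+\Big(\frac12-\frac1\beta\Big)\frac{d}{ds}\log|G'(s)|,\qquad Z:=\|\Psi\|_{C^5(J_2)} .
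\end{equation}
On the circle the sum runs over the period $[0,M)$. By Property 1, its nonzero terms have $s_j$ bounded away from $J_2$.

\begin{lemma}\label{lem:R}
For large $N$ we have $\E[1_\Omega Z^2]\le C$. Let $x$ be a configuration in $\Omega$, and let $v$ be supported on $\Lambda$, with $|v_i|\le2\rho$ and $x+v$ increasing. Then
\begin{equation}\label{eq:R}
|R(x+v)-R(x)|\le C(\|v\|+\varepsilon_N)(Z+\|v\|+\varepsilon_N).
\end{equation}
\end{lemma}
\begin{proof}
By Taylor's formula, the sum in \eqref{eq:Psi} equals
\[
-\frac1N\sum_j\frac{\omega'(j/N)\,u_j}{s-j/N}+\mathcal O(\varepsilon_N)
\]
in $C^5(J_2)$. Its norm is therefore at most $C(\|u\|+\varepsilon_N)$, and the first assertion follows from \eqref{eq:P2}.

By \eqref{eq:balance} we have $\int K(s,\lambda)\,d\sigma(\lambda)=U(G(s))-NW(s)+\text{const}$. Also, $\partial_sK(s,\lambda)$ equals $\frac12\frac{d}{ds}\log|G'(s)|$ at $\lambda=G(s)$. Differentiating \eqref{eq:H} and \eqref{eq:H0}, we obtain
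\[
\frac{\partial R}{\partial x_i}=\frac1N\Psi(s_i),\qquad i\in\Lambda .
\]
The same formula holds at $x+\tau v$ for $0\le\tau\le1$, with the function $\Psi_\tau$ of that configuration. Only the first term of \eqref{eq:Psi} depends on $\tau$, and
\[
\Psi_\tau(s)-\Psi(s)=-\frac\tau N\sum_{j\in\Lambda}v_j\,\partial_t\partial_sK(s,G(t))\Big|_{t=j/N}+\mathcal O(\varepsilon_N)
\]
in $C^5(J_2)$. Hence $\|\Psi_\tau\|_{C^5(J_2)}\le Z+C(\|v\|+\varepsilon_N)$. Finally,
\[
\frac{d}{d\tau}R(x+\tau v)=\frac1N\sum_{i\in\Lambda}v_i\Psi_\tau(i/N)+\mathcal O\big(\varepsilon_N\|\Psi_\tau\|_{C^1(J_2)}\big),
\]
and the sum on the right is at most $C\|v\|\,\|\Psi_\tau\|_{C^5(J_2)}$ in absolute value. Integration in $\tau$ gives \eqref{eq:R}.
\end{proof}

\subsection{Small gaps}
Let $g_i:=x_{i+1}-x_i$.
\begin{lemma}\label{lem:gaps}
With probability tending to one,
\begin{equation}\label{eq:gaps}
\sum_{i/N\in J_0}g_i^{-2}\le\rho^{10}N^{2-\alpha}.
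\end{equation}
\end{lemma}
\begin{proof}
Let $\Omega':=\Omega\cap\{Z\le N^{1/2}\}$, whose probability tends to one, and fix $i$ with $i/N\in J_0$. On $\Omega'$, Property 1 implies that $g_{i+m}\ge\frac12$ for some $1\le m\le\lceil4\rho\rceil$.

Fix $m$, and translate the block $x_{i+1},\dots,x_{i+m}$ to the right by $\tau\in[0,\rho^{-2}]$. This has the following effects on the energy.
\begin{itemize}
\item By \eqref{eq:R}, $R$ changes by $\mathcal O(1)$.
\item The second sum in \eqref{eq:H0} changes by $\mathcal O(m\tau)=\mathcal O(1)$.
\item For $j$ in the block and $l>i+m$ with $\omega_l\ne0$, we have $x_l-x_j\ge\max(\frac12,l-j-2\rho)$. So the interaction with the particles on the right increases by at most $C\tau m(\rho+\log N)=\mathcal O(1)$.
\item All distances to the particles on the left increase.
\end{itemize}
Keeping from the last item only the pair $(i,i+1)$, we see that the density is multiplied by at least $C^{-1}((g_i+\tau)/g_i)^\beta$.

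Now condition on everything except the position of the block, and let $p(g)$ be the conditional density of $g_i$. Suppose that $g\le\frac12\rho^{-2}$ gives a configuration in $\Omega'$ with $g_{i+m}\ge\frac12$. Then $p(g)\le C(\rho^2g)^\beta p(g')$ for all $g'\in[\frac12\rho^{-2},\rho^{-2}]$. Averaging over $g'$ gives $p(g)\le C\rho^2(\rho^2g)^\beta$. We integrate in $g$ and sum over $m$ to get
\[
\Prob\big(\Omega'\cap\{\rho^2g_i\le t\}\big)\le C\rho\,t^{1+\beta},
\]
first for $t\le\frac12$ and then trivially for all $t>0$. Since $\alpha<\beta$ and $\alpha\le\frac12$, it follows that $\E[1_{\Omega'}g_i^{-1-\alpha}]\le C\rho^4$. By Markov's inequality, $\sum g_i^{-1-\alpha}\le\rho^5N$ with probability tending to one. This implies \eqref{eq:gaps}, because $\sum g_i^{-2}\le(\sum g_i^{-1-\alpha})^{2/(1+\alpha)}$ and $2/(1+\alpha)\le2-\alpha$.
\end{proof}

For $B\ge1$ we define the \emph{good event} $\mathcal G_B$ to be the part of $\Omega$ on which \eqref{eq:gaps} holds and $Z+\|u\|\le B$. By Lemmas~\ref{lem:apriori}--\ref{lem:gaps},
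\begin{equation}\label{eq:good}
\Prob(\mathcal G_B)\ge1-CB^{-2}-o(1).
\end{equation}

\section{Gluing Two Gases}
Let $X$ and $Y$ be two independent gases at scale $N$, with energies $H^X$ and $H^Y$. Let $\theta:\R\to[0,\pi/2]$ be a smooth function, independent of $N$ and supported in the interior of $J_0$. Put $\theta_i:=\theta(i/N)$ and $\chi_i:=\sin^2\theta_i$. Given configurations $x$ of $X$ and $y$ of $Y$, define $z$ and $z'$ by \eqref{eq:z}. Outside $\Lambda$, the configuration $z$ agrees with $x$ and $z'$ agrees with $y$. Note that $w=u^y-u^x$ is the difference of the two displacement sequences.

\subsection{The cost in energy}
With $k_\theta$ as in \eqref{eq:k}, put
\[
\mathcal Q_\theta(w):=\frac1{N^2}\sum_{i,j}\omega_i\omega_j\,k_\theta(i/N,j/N)\,w_iw_j .
\]
\begin{lemma}\label{lem:cost}
Let $x$ and $y$ belong to the good events $\mathcal G_B$ of their respective gases. For large $N$ the configurations $z$ and $z'$ are increasing, and
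\begin{equation}\label{eq:cost}
H^X(z)+H^Y(z')-H^X(x)-H^Y(y)\le\tfrac12\mathcal Q_\theta(w)+C\|\chi w\|\big(B+\|\chi w\|\big)+o(1).
\end{equation}
The constant $C$ does not depend on $\theta$ or $B$. For fixed $\theta$ and $B$, the term $o(1)$ is uniform in $x$ and $y$.
\end{lemma}
\begin{proof}
For $i<j$ with $i/N,j/N\in J_3$, let
\[
t_{ij}:=\frac{w_iw_j\sin^2(\theta_i-\theta_j)}{(x_j-x_i)(y_j-y_i)}=\frac{k_\theta(i/N,j/N)\,w_iw_j}{N^2}\cdot\frac{(j-i)^2}{(x_j-x_i)(y_j-y_i)} .
\]
We have $|w_i|\le2\rho$ and $k_\theta\le C_\theta$.

If $j-i\ge4\rho$, the last fraction is $1+\mathcal O(\rho/(j-i))$. Replacing it by $1$ in all these terms causes a total error of at most $C_\theta\rho^3N^{-1}\log N$. Moreover $|t_{ij}|\le C_\theta\rho^2N^{-2}$ for these pairs.

If $j-i<4\rho$, then $t_{ij}=0$ unless $i/N\in J_0$, and in that case $|t_{ij}|\le C_\theta\rho^4N^{-2}/(g_i^xg_i^y)$. By \eqref{eq:gaps} and the Cauchy-Schwarz inequality, the sum of $|t_{ij}|$ over these pairs is at most $C_\theta\rho^{15}N^{-\alpha}=C_\theta N^{-\alpha/4}$. The terms of $\mathcal Q_\theta(w)$ with $|j-i|<4\rho$ contribute at most $C_\theta\rho^3/N$.

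Altogether,
\begin{equation}\label{eq:tsum}
\sum_{i<j}t_{ij}^2=o(1),\qquad\sum_{i<j}\omega_i\omega_jt_{ij}=\tfrac12\mathcal Q_\theta(w)+o(1).
\end{equation}
In particular all $|t_{ij}|\le\frac12$ for large $N$. Dropping the square in \eqref{eq:key}, we get
\[
(z_j-z_i)(z_j'-z_i')\ge(1-t_{ij})(x_j-x_i)(y_j-y_i)>0 .
\]
The two factors on the left have the positive sum $(x_j-x_i)+(y_j-y_i)$, so both are positive. Thus $z$ and $z'$ are increasing.

Since $-\log(1-t)\le t+t^2$ for $|t|\le\frac12$, the first sum in \eqref{eq:H0} contributes at most $\frac12\mathcal Q_\theta(w)+o(1)$ to the left side of \eqref{eq:cost}. The second sum contributes a nonpositive amount by \eqref{eq:convex}, because $z_i$ and $z_i'$ lie between $x_i$ and $y_i$ and have the same sum. The two remainders are bounded by Lemma~\ref{lem:R} with $v=\pm\chi w$, where $\|\chi w\|\le C_\theta B$.
\end{proof}

\subsection{A cut-off function of small cost}
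The average of $u$ on the scale $2^{-n}$ has size $\sqrt n$. A step of $\theta$ of height $d_n$ on that scale therefore costs about $nd_n^2$. Since $\sum1/n$ diverges, we can have $\sum d_n=\pi/2$ with $\sum nd_n^2$ as small as we please.

To make this precise, let $\eta_n(s):=\eta(2^n(s-s_0))$. For integers $2\le n_0<L$ put
\begin{equation}\label{eq:theta}
\theta:=c\sum_{n=n_0}^L\frac{\eta_n}{n},\qquad c:=\frac\pi2\Big(\sum_{n=n_0}^L\frac1n\Big)^{-1}.
\end{equation}
We take $n_0$ so large that $\theta$ is supported in the interior of $J_0$, and $L$ so large that $c\le1$. Then $\theta=\pi/2$ for $|s-s_0|\le2^{-L}$. Define
\begin{equation}\label{eq:S}
S(u):=c^2\sum_{n=0}^L\frac{\|u\|_n^2}{(n+1)^2}+\sum_{n=n_0-1}^L2^{-n}\|u\|_n .
\end{equation}

\begin{lemma}\label{lem:small}
For this $\theta$ we have $|\mathcal Q_\theta(w)|+\|\chi w\|\le C\big(S(u^x)+S(u^y)\big)$, where $C$ does not depend on $n_0$ or $L$.
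\end{lemma}
\begin{proof}
We use the partition of unity $\phi_0:=1-\eta_1$, $\phi_n:=\eta_n-\eta_{n+1}$ for $0<n<L$, and $\phi_L:=\eta_L$. On the support of $\phi_n$ in $J_3$ we have $|s-s_0|\le2^{1-n}$, and also $|s-s_0|\ge2^{-n-1}$ if $n<L$. There
\begin{equation}\label{eq:thetader}
|\theta^{(p)}(s)|\le C_p\,c\,2^{np}/(n+1),\qquad p\ge1 .
\end{equation}
Let $n\le l$, and let $s$ and $t$ lie in the supports of $\phi_n$ and $\phi_l$ in $J_3$. Since $\theta$ is even about $s_0$, we have $|\theta(s)-\theta(t)|\le Cc(l-n+1)/(n+1)$. We claim that for $p,q\le5$,
\begin{equation}\label{eq:kder}
|\partial_s^p\partial_t^qk_\theta(s,t)|\le C\,2^{np+lq}\,2^{2n}\,\frac{c^2(l-n+1)^2}{(n+1)^2}.
\end{equation}
If $|s-t|\ge2^{-n-3}$, this follows by differentiating \eqref{eq:k}. Indeed, each term in a derivative of $\sin^2(\theta(s)-\theta(t))$ contains at least two factors that are derivatives of $\theta$ or are $\mathcal O(|\theta(s)-\theta(t)|)$. If $|s-t|<2^{-n-3}$, then \eqref{eq:thetader} holds, with larger constants, on the whole segment from $s$ to $t$. We then obtain \eqref{eq:kder} by writing
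\[
\frac{\sin(\theta(s)-\theta(t))}{s-t}=\frac{\sin(\theta(s)-\theta(t))}{\theta(s)-\theta(t)}\int_0^1\theta'(t+\tau(s-t))\,d\tau .
\]

Now insert $\phi_n(s)\phi_l(t)$ into $\mathcal Q_\theta$ and apply \eqref{eq:norm} in each variable. Using $l+1\le(n+1)(l-n+1)$, we get
\[
|\mathcal Q_\theta(w)|\le Cc^2\sum_{n\le l}2^{n-l}(l-n+1)^3\,\frac{\|w\|_n}{n+1}\,\frac{\|w\|_l}{l+1}\le Cc^2\sum_{n=0}^L\frac{\|w\|_n^2}{(n+1)^2}.
\]
Next, let $\varphi$ be a test function for $\|\cdot\|_0$. Then $\varphi\,\phi_n\sin^2\theta$ vanishes for $n<n_0-1$, and otherwise it is $C2^{-n}$ times a test function for $\|\cdot\|_n$. Hence $\|\chi w\|\le C\sum_{n=n_0-1}^L2^{-n}\|w\|_n$. The lemma follows from $\|w\|_n\le\|u^x\|_n+\|u^y\|_n$.
\end{proof}

\subsection{The gluing inequality}
Let $I\Subset I'\Subset(0,1)$. For a gas $X$, let $X^{\rm in}$ be the set of points $x_j$ in $NI$, and let $X^{\rm out}$ be the set of particles $\lambda_j$ that are not in $G(I')$.

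\begin{theorem}\label{thm:glue}
Let $I'\Subset(0,1)$ and $\delta>0$.
\begin{itemize}
\item[1.] For every $I\Subset I'$ there are $C$ and $N_0$ with the following property. If $N\ge N_0$ and $X$, $Y$ are independent gases at scale $N$, then for every Borel set $\mathcal A$,
\begin{equation}\label{eq:glue}
\Prob\big((X^{\rm out},Y^{\rm in})\in\mathcal A\big)\le C\,\Prob\big((X^{\rm out},X^{\rm in})\in\mathcal A\big)+\delta .
\end{equation}
\item[2.] Every interior point $s_0$ of $I'$ has a neighborhood $I$ for which this holds with $C=1+\delta$.
\end{itemize}
\end{theorem}
\begin{proof}
\underline{The basic inequality.} Choose the intervals so that $J_3\subset I'$, and suppose that $\theta=\pi/2$ on a neighborhood of $I$. Let $\mathcal G^X$ and $\mathcal G^Y$ be subsets of the good events $\mathcal G_B$ of the two gases. Suppose that the left side of \eqref{eq:cost} is at most a constant $D$ for all $x\in\mathcal G^X$ and $y\in\mathcal G^Y$. We claim that for large $N$,
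\begin{equation}\label{eq:basic}
\Prob\big((X^{\rm out},Y^{\rm in})\in\mathcal A\big)\le e^{\beta D}\,\Prob\big((X^{\rm out},X^{\rm in})\in\mathcal A\big)+\Prob(X\notin\mathcal G^X)+\Prob(Y\notin\mathcal G^Y).
\end{equation}
Condition both gases on their particles with labels outside $\Lambda$. Consider only conditions that can be completed to configurations in $\mathcal G^X$ and $\mathcal G^Y$. Then the neighbors of $\Lambda$ lie in $NJ_2$, so $X^{\rm out}$ is determined. The conditional densities $p$ and $q$ on $\R^\Lambda$ are proportional to $e^{-\beta H^X}$ and $e^{-\beta H^Y}$. Put
\begin{align*}
f_1(x)&:=p(x)\,1\{x\in\mathcal G^X\},& f_2(y)&:=q(y)\,1\{y\in\mathcal G^Y\}\,1\{(X^{\rm out},y^{\rm in})\in\mathcal A\},\\
f_3(z)&:=e^{\beta D}p(z)\,1\{(X^{\rm out},z^{\rm in})\in\mathcal A\},& f_4(z')&:=q(z').
\end{align*}
Suppose that $f_1(x)f_2(y)>0$. If $\chi_i=1$ then $z_i=y_i$. If $\chi_i<1$, then by Property 1 neither $z_i$ nor $y_i$ lies in $NI$. Thus $z^{\rm in}=y^{\rm in}$, and Lemma~\ref{lem:cost} gives $f_1(x)f_2(y)\le f_3(z)f_4(z')$. We apply Lemma~\ref{lem:four} and integrate over the conditions. This proves \eqref{eq:basic}.

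Since $z_i=y_i$ for $i/N\in I$, the same argument proves \eqref{eq:basic} when the inner parts are taken to be the \emph{labeled} configurations $(x_i)_{i/N\in I}$ and $(y_i)_{i/N\in I}$.

\smallskip\noindent
\underline{Proof of part 1.} Take $I\Subset J_0$ and fix any $\theta$ equal to $\pi/2$ near $I$. By \eqref{eq:good} we may choose $B$ so that $\Prob(\mathcal G_B)\ge1-\delta/2$ for large $N$. The kernel $k_\theta$ is smooth, so $|\mathcal Q_\theta(w)|\le C_\theta\|w\|^2$. Also $\|\chi w\|\le C_\theta\|w\|$ and $\|w\|\le2B$. By Lemma~\ref{lem:cost} we may take $D=C_\theta B^2$ on the good events, and \eqref{eq:basic} gives \eqref{eq:glue}. It also gives the labeled version of \eqref{eq:glue}.

\smallskip\noindent
\underline{Proof of part 2.} Take $J_0$ with $s_0$ in its interior, and $\theta$ as in \eqref{eq:theta}. Choose $B$ so that $\Prob(\mathcal G_B)\ge1-\delta/4$ for large $N$. By Lemmas~\ref{lem:cost} and \ref{lem:small} there is $\kappa>0$, independent of $n_0$ and $L$, such that on the events $\mathcal G_B\cap\{S(u)\le\kappa\}$ we may take $D=\beta^{-1}\log(1+\delta)$ for large $N$. It remains to choose $n_0$ and $L$ so that, for every gas and all large $N$,
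\begin{equation}\label{eq:Ssmall}
\Prob(S(u)>\kappa)\le\delta/4 .
\end{equation}
For circular ensembles, Property 3 gives, for large $N$,
\[
\E[1_\Omega S(u)]\le C\big(c^2\log L+n_02^{-n_0}\big).
\]
Since $c\sim\pi/(2\log L)$ as $L\to\infty$, the right side is as small as we wish if we take first $n_0$ and then $L$ large.

For \eqref{eq:ens}, note that $S(u)$ is a function of $(x_i)_{i/N\in J_3}$. Apply the labeled version of part 1 to the interval $J_3$, with a new family of auxiliary intervals inside $J$ and hence with the same labels. It shows that the probability in \eqref{eq:Ssmall} is at most $\delta/8$ plus a constant times the corresponding probability for the circular ensemble. The constant does not depend on $n_0$ or $L$. So \eqref{eq:Ssmall} can be arranged for all gases at once. Now \eqref{eq:basic} gives the assertion with $I=[s_0-2^{-L-1},s_0+2^{-L-1}]$.
\end{proof}

\section{Proofs of Theorems \ref{thm:TV} and \ref{thm:cont}}
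For finite $M$, Theorem~\ref{thm:cont} is part 1 of Theorem~\ref{thm:glue}, applied to sets $\mathcal A$ that depend only on the inner part and to both orderings of the two gases.

To reach $M=\infty$, fix $N$. An inequality $P(A)\le CQ(A)+\delta$, valid for all events $A$, is equivalent to $\int f\,dP\le C\int f\,dQ+\delta$ for all continuous $f$ with values in $[0,1]$. One direction follows by integrating over level sets, and the other by approximation in $L^1(P+Q)$. Such an inequality is therefore preserved under weak limits of $P$ or of $Q$. The restriction of $Q_M$ to $NI$ converges weakly to that of $Q_\infty$, because $\Sine$ almost surely has no point at the endpoints of $NI$. This proves Theorem~\ref{thm:cont}.

For Theorem~\ref{thm:TV}, we may pass to a subsequence and assume that $I_N$ shrinks to a point $s_0\in(0,1)$. Given $\delta>0$, let $I$ be the neighborhood from part 2 of Theorem~\ref{thm:glue}. For large $N$ we have $I_N\subset I$, and $Q_M(A)\le(1+\delta)P_N(A)+\delta$ for all $M\ge N$ and $A\in\mathcal F(NI)$. Letting $M\to\infty$ as above gives $Q_\infty(A)-P_N(A)\le2\delta$. Applying this also to the complement of $A$ gives $|Q_\infty(A)-P_N(A)|\le2\delta$. The same argument applies with $Q_N$ in place of $P_N$. \qed

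\section{Application to the Characteristic Polynomial}
For a gas at scale $N$, let $\Phi(s)$ be any one of the three fields
\[
\nu(\log|G(s)-\cdot\,|),\qquad\pi h^\circ(s),\qquad-\pi h^\circ(s).
\]
For \eqref{eq:ens} these are the fields of Theorem~\ref{thm:FHK} at $x=G(s)$. For the circular ensemble they are the real part and, with both signs, the imaginary part of $\sum_j\log(1-e^{2\pi i(Ns-x_j)/M})$. As functions of the point $Ns$ on the circle they do not depend on the scale $N$. The theorem of Chhaibi, Madaule and Najnudel \cite{CMN} states that for each of the three fields, and for every $\beta>0$,
\begin{equation}\label{eq:CMN}
\sup_{\text{circle}}\Phi-m_M\quad\text{is tight as $M\to\infty$.}
\end{equation}

\subsection{Localization of the fields}
Let $I_0\Subset(0,1)$ have positive length, and choose $J_2\supset I_0$. Let $\mathcal L(s)$ be, respectively,
\[
\sum_j\omega(s_j)\log|s-s_j|-NW(s)\qquad\text{or}\qquad\pm\pi\Big(h(s)-\frac{\int h\omega\,dt}{\int\omega\,dt}\Big).
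\]
For $s\in I_0$ this is a function of the unlabeled points in $NJ_3$, and it is the same function for all gases. The difference $\Phi-\mathcal L$ equals $\nu(K(s,\cdot))$ or $\pm\pi\int h^\circ\omega/\int\omega$. By Property 2,
\begin{equation}\label{eq:loc}
\sup_{I_0}|\Phi-\mathcal L|\quad\text{is tight}
\end{equation}
for \eqref{eq:ens}, and for circular ensembles with $M/N$ bounded.

\subsection{The maximum over an arc}
\begin{lemma}\label{lem:arc}
For the circular ensemble with $M=N$, the sequence $\sup_{I_0}\Phi-m_N$ is tight.
\end{lemma}
\begin{proof}
The upper bound is contained in \eqref{eq:CMN}. If the lower bound fails, there are $p>0$ and $t_N\to\infty$ such that, along a subsequence,
\begin{equation}\label{eq:bad}
Q_N\Big(\sup_{I_0}\Phi<m_N-2t_N\Big)\ge2p .
\end{equation}
Fix an integer $k\ge1$, put $n:=\lfloor N|I_0|/k\rfloor$, and choose $k$ disjoint open intervals of length $n$ in $NI_0$. A rotation carries any one of them to $(0,n)$, and the ensemble is then a gas at scale $n$ with $M=N$. At scale $n$, construct $\mathcal L$ for the interval $[\frac14,\frac34]$, with intervals $J_2,J_3$ and a function $\omega$ that do not depend on $k$. Let $A$ be the event
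\[
\sup_{[1/4,3/4]}\mathcal L\ge m_n-t_N ,
\]
and let $A_j$ be the copy of $A$ in the $j$-th interval.

Since $k$ is fixed, $N/n$ and $m_N-m_n$ are bounded. By \eqref{eq:loc} and \eqref{eq:bad}, for large $N$ the probability that none of the $A_j$ occurs is at least $p$. So the event $E_j$ that no $A_l$ with $l\ne j$ occurs has $Q_N(E_j)\ge p$. It depends only on the points outside the $j$-th interval.

For the circular ensemble with $n$ points, the arc $n[\frac14,\frac34]$ is half of the circle. Rotation invariance, \eqref{eq:CMN} and \eqref{eq:loc} therefore give $Q_n(A)\ge\frac13$ for large $N$.

Apply part 1 of Theorem~\ref{thm:glue} at scale $n$, with $I=J_3$ and $\delta=p/6$. Let $X$ be the rotated ensemble with $N$ points, let $Y$ be the ensemble with $n$ points, and let $\mathcal A=E_j\times A$. We obtain
\[
\frac p3\le C\,Q_N(E_j\cap A_j)+\frac p6 .
\]
The constant $C$ does not depend on $k$, because Theorem~\ref{thm:glue} is uniform in the size of the circular ensemble. The events $E_j\cap A_j$, $1\le j\le k$, are disjoint. Hence $k\le6C/p$, which is absurd since $k$ is arbitrary.
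\end{proof}

\subsection{Proof of Theorem \ref{thm:FHK}}
Let $I_0:=F(\mathcal I)$. By Lemma~\ref{lem:arc} and \eqref{eq:loc}, the sequence $\sup_{I_0}\mathcal L-m_N$ is tight under $Q_N$. It is measurable with respect to $\mathcal F(NJ_3)$, so by Theorem~\ref{thm:cont} it is tight under $P_N$. Using \eqref{eq:loc} once more, we conclude that $\sup_{I_0}\Phi-m_N$ is tight for the ensemble \eqref{eq:ens}. \qed

\appendix
\section{Proof of the A Priori Estimates}
We begin by reducing the norms \eqref{eq:norm} to linear statistics. Suppose that Property 1 holds. The lattice $x_i=i$ has height function $\lfloor Ns\rfloor-Ns$, and moving the $i$-th point from $i$ to $x_i$ changes $\int h\varphi\,ds$ by $-\int_{i/N}^{s_i}\varphi\,ds$. So for $\varphi$ supported in $J_3$,
\begin{equation}\label{eq:conv}
\frac1N\sum_iu_i\varphi(i/N)=-\int h\varphi\,ds-\frac12\int\varphi\,ds+\mathcal O(\varepsilon_N\|\varphi\|_{C^1}).
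\end{equation}
Let $\zeta$ be a smooth function supported in $J$ and equal to $1$ on $J_3$, and put
\[
e_{n,k}(s):=2^n\zeta(s)\,\eta(2^{n-1}(s-s_0))\exp\big(2\pi ik\,2^{n-3}(s-s_0)\big).
\]
Expansion in a Fourier series of period $2^{3-n}$ writes each test function for $\|\cdot\|_n$ as $\sum_kc_ke_{n,k}$ with $|c_k|\le C(1+|k|)^{-5}$. Therefore, for $N\ge N_0(n)$,
\begin{equation}\label{eq:fourier}
\|u\|_n\le C+C\sum_{k\in\mathbb Z}(1+|k|)^{-5}\Big|\int h\,e_{n,k}\,ds\Big| .
\end{equation}

\subsection{The ensemble on the line}
Let $F(\gamma_j)=j/N$ with $\gamma_j\in[a,b]$, and let $\hat\jmath:=\min(j,N+1-j)$. We use the rigidity theorem of Bourgade, Erd\H{o}s and Yau \cite[Theorem 2.4]{BEY2}, which holds under Conditions 0--2 for all $\beta>0$. It states that for each $\epsilon>0$ there is $c_\epsilon>0$ such that, for large $N$ and all $j$,
\[
\Prob\big(|\lambda_j-\gamma_j|>N^{-2/3+\epsilon}\hat\jmath^{-1/3}\big)\le e^{-N^{c_\epsilon}} .
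\]
Take $\epsilon=\alpha/50$, and let $\Omega$ be the event that none of these deviations occurs. Property 1 follows. Moreover, on $\Omega$ all the eigenvalues lie in a fixed interval $\mathcal N\Supset[a,b]$ on whose closure $r>0$, and
\begin{equation}\label{eq:count}
\sup_x|\#\{j:\lambda_j\le x\}-NF(x)|\le CN^{2\epsilon}.
\end{equation}

We next show, by the loop equation method of \cite{Joh}, that
\begin{equation}\label{eq:linevar}
\E[1_\Omega|\nu(f)|^2]\le C\|f\|_{C^4}^2 ,
\end{equation}
where the norm is taken on a fixed bounded interval. For smooth compactly supported $\xi$, let $D_\xi(x,y):=(\xi(x)-\xi(y))/(x-y)$. The substitution $\lambda_j\mapsto\lambda_j+\tau\xi(\lambda_j)$ in \eqref{eq:ens} shows that $\E\,e^{\mathcal J(\tau)}=1$ for small $\tau$, where
\[
\mathcal J(\tau):=\beta\sum_{i<j}\log(1+\tau D_\xi(\lambda_i,\lambda_j))+\sum_j\log(1+\tau\xi'(\lambda_j))-\frac{\beta N}2\sum_j\big(V(\lambda_j+\tau\xi(\lambda_j))-V(\lambda_j)\big).
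\]
Differentiating twice, we get $\E\,\mathcal J'(0)^2=-\E\,\mathcal J''(0)\le CN^2\|\xi\|_{C^1}^2$, provided that $\xi$ is supported in a fixed interval. On the other hand, \eqref{eq:EL} gives $\iint D_\xi\,d\mu\,d\mu=\int\xi V'\,d\mu$, and so
\[
\mathcal J'(0)=\beta N\nu(\Xi\xi)+\Big(1-\frac\beta2\Big)\sum_j\xi'(\lambda_j)+\frac\beta2\iint D_\xi\,d\nu\,d\nu,\qquad\Xi\xi(x):=\int D_\xi(x,y)\,d\mu(y)-\tfrac12\xi(x)V'(x).
\]
Two integrations by parts and \eqref{eq:count} bound the double integral on $\Omega$ by $CN^{4\epsilon}\|\xi\|_{C^3}$. Hence $\E[1_\Omega|\nu(\Xi\xi)|^2]\le C\|\xi\|_{C^3}^2$.

It remains to invert $\Xi$. Let
\[
\Xi_0p(x):=\int_a^b\frac{p(x)-p(y)}{x-y}\sqrt{(y-a)(b-y)}\,dy-\pi\Big(x-\frac{a+b}2\Big)p(x).
\]
One checks on Chebyshev polynomials that $\Xi_0Tf=\bar f-f$, where $\bar f$ is the mean of $f$ for the arcsine law on $[a,b]$. By approximation this holds for all smooth $f$. Then \eqref{eq:r} gives $\Xi_0r=-V'/2$, and consequently $\Xi\xi=\Xi_0(r\xi)$. So we may take $\xi=-Tf/r$ on $\mathcal N$, cut off outside. Then $\Xi\xi=f-\bar f$ on $\mathcal N$ and $\|\xi\|_{C^3}\le C\|f\|_{C^4}$, which proves \eqref{eq:linevar}.

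For $\varphi$ supported in $J$ we have $\int h\varphi\,ds=\nu(f)$ with $f(\lambda)=\int_{F(\lambda)}^1\varphi\,ds$. For $\varphi=e_{0,k}$ this function has $\|f\|_{C^4}\le C(1+|k|)^3$, so \eqref{eq:fourier} and \eqref{eq:linevar} give $\E[1_\Omega\|u\|^2]\le C$. The tightness of $\int h\omega\,ds$ follows in the same way. Finally, apply \eqref{eq:linevar} to $\partial_s^pK(s,\cdot)$ for $p\le7$, integrate over $s\in J_2$, and use the Sobolev embedding. This gives the remaining assertions of Property 2.

\subsection{The circular ensemble}
We use two known bounds, valid for all $\beta>0$ and all $M$.
\begin{itemize}
\item The number of points in an interval of length $l\le M$ has variance at most $C\log(2+l)$ (Najnudel and Vir\'ag \cite{NV}).
\item For $1\le k\le M/2$ we have $\E|\sum_je^{2\pi ikx_j/M}|^2\le Ck$ (Jiang and Matsumoto \cite[Theorem 1]{JM}).
\end{itemize}

Label the points for the moment as in \eqref{eq:circ}. By the first bound and Chebyshev's inequality, $\Prob(|x_i-i|>C\sqrt{\log N})\le\frac14$ for $1\le i\le N$. The density \eqref{eq:circ} is log-concave, since $\log\sin$ is concave on $(0,\pi)$. Borell's lemma \cite{Bor} therefore gives
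\[
\Prob\big(|x_i-i|>\tau\sqrt{\log N}\big)\le Ce^{-\tau/C},\qquad\tau>0 .
\]
So the event $\Omega:=\{\max_{i\le N}|x_i-i|\le\log^2N\}$ has probability tending to one. On $\Omega$ the shift of labels defined in Section 2 is $\mathcal O(\log^2N)$, and Property 1 follows.

Now regard test functions as $\ell$-periodic functions of the variable $t$, where $\lambda=G(t)$. Let $\hat f_k:=\ell^{-1}\int_0^\ell f(t)e^{-2\pi ikt/\ell}dt$. We claim that
\begin{equation}\label{eq:circvar}
\E|\nu(f)|^2\le C\sum_k|k||\hat f_k|^2+CN^{-2}\|f''\|_{L^1}^2 .
\end{equation}
Write $f=f_1+f_2$, where $f_1$ has the coefficients $\eta(4k/M)\hat f_k$. By rotation invariance distinct Fourier modes are uncorrelated, so the second bound above controls $\nu(f_1)$ by the first term of \eqref{eq:circvar}. Let $\Theta$ be the bounded, rapidly decreasing function with Fourier transform $(\eta(4\xi)-1)/(2\pi\xi)^2$. Then
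\[
\nu(f_2)=\frac1N\int_0^\ell f''(t)\sum_{j\in\mathbb Z}\Theta(x_j-Nt)\,dt .
\]
The sum has bounded second moment, by the first bound applied to unit intervals. This proves \eqref{eq:circvar}.

For $p\ge1$ and $s\in J_2$, the function $f(t)=\partial_s^pK(s,G(t))$ satisfies $|f^{(q)}(t)|\le C_{p,q}(1+d(s,t))^{-1-q}$, where $d$ is the distance on $\R/\ell\mathbb Z$. Since $\sum|k||\hat f_k|^2\le\|f\|_{L^2}\|f'\|_{L^2}$, the right side of \eqref{eq:circvar} is bounded uniformly in $\ell$. The Sobolev embedding in $s$ then bounds the second term of \eqref{eq:P2}. If $\ell$ is bounded, the same argument applies with $p=0$. In that case we also have $\int h^\circ\omega\,ds=-\nu(f)$ with $f'=\omega-\ell^{-1}\int\omega$, which is tight by \eqref{eq:circvar}.

Finally, let $g:=e_{n,k}-\varphi_*\int e_{n,k}$, and let $f$ be the primitive of $g$ that is supported in $(0,1)$. By our choice of labels, $\int he_{n,k}\,ds=-\nu(f)+\mathcal O(1)$. The Fourier transform of $g$ satisfies $|\hat g(\xi)|\le C\min(|\xi|,1)$, and $\|g\|_{L^2}^2\le C2^n$. Splitting the sum at $|\xi|=2^n$, we find
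\[
\sum_j|j||\hat f_j|^2=\frac1{4\pi^2\ell}\sum_{0\ne\xi\in\ell^{-1}\mathbb Z}\frac{|\hat g(\xi)|^2}{|\xi|}\le C(n+1).
\]
Also $\|f''\|_{L^1}\le C2^n(1+|k|)$. By \eqref{eq:circvar} and \eqref{eq:fourier}, $\E[1_\Omega\|u\|_n^2]\le C(n+1)$ for $N\ge N_0(n)$. This is Property 3, and the case $n=0$ completes the proof of Property 2. \qed

\begin{thebibliography}{99}
\bibitem{As} T. Assiotis, ``Uniqueness for DLR equations of $\Sine$,'' arXiv:2609.06832, 2026.
\bibitem{AS} T. Assiotis and K. Suzuki, ``Sine beta is tail trivial,'' arXiv:2610.10849, 2026.
\bibitem{BFG} F. Bekerman, A. Figalli, and A. Guionnet, ``Transport maps for $\beta$-matrix models and universality,'' \textit{Commun. Math. Phys.}, \textbf{338}, 589--619, 2015.
\bibitem{Bor} C. Borell, ``Convex measures on locally convex spaces,'' \textit{Ark. Mat.}, \textbf{12}, 239--252, 1974.
\bibitem{BEY1} P. Bourgade, L. Erd\H{o}s, and H.-T. Yau, ``Universality of general $\beta$-ensembles,'' \textit{Duke Math. J.}, \textbf{163}, 1127--1190, 2014.
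\bibitem{BEY2} P. Bourgade, L. Erd\H{o}s, and H.-T. Yau, ``Edge universality of beta ensembles,'' \textit{Commun. Math. Phys.}, \textbf{332}, 261--353, 2014.
\bibitem{BH} P. Bourgade and J. Huang, ``Loop equations characterize random matrix statistics,'' arXiv:2607.07617, 2026.
\bibitem{BLZ} P. Bourgade, P. Lopatto, and O. Zeitouni, ``Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices,'' \textit{Geom. Funct. Anal.}, \textbf{35}, 2025.
\bibitem{CL} S. Chabredier and T. Lebl\'e, ``DLR variational principle for the one-dimensional log-gas and another proof of existence of Sine-beta,'' arXiv:2611.19271, 2026.
\bibitem{CMN} R. Chhaibi, T. Madaule, and J. Najnudel, ``On the maximum of the C$\beta$E field,'' \textit{Duke Math. J.}, \textbf{167}, 2243--2345, 2018.
\bibitem{CFLW} T. Claeys, B. Fahs, G. Lambert, and C. Webb, ``How much can the eigenvalues of a random Hermitian matrix fluctuate?,'' \textit{Duke Math. J.}, \textbf{170}, 2085--2235, 2021.
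\bibitem{CM} D. Cordero-Erausquin and B. Maurey, ``Some extensions of the Pr\'ekopa-Leindler inequality using Borell's stochastic approach,'' \textit{Studia Math.}, \textbf{238}, 201--233, 2017.
\bibitem{DKMVZ} P. Deift, T. Kriecherbauer, K. T.-R. McLaughlin, S. Venakides, and X. Zhou, ``Uniform asymptotics for polynomials orthogonal with respect to varying exponential weights and applications to universality questions in random matrix theory,'' \textit{Comm. Pure Appl. Math.}, \textbf{52}, 1335--1425, 1999.
\bibitem{EHL} M. Erbar, M. Huesmann, and T. Lebl\'e, ``The one-dimensional log-gas free energy has a unique minimizer,'' \textit{Comm. Pure Appl. Math.}, \textbf{74}, 615--675, 2021.
\bibitem{FP} J. Fr\"ohlich and C. Pfister, ``On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems,'' \textit{Commun. Math. Phys.}, \textbf{81}, 277--298, 1981.
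\bibitem{FHK} Y. V. Fyodorov, G. A. Hiary, and J. P. Keating, ``Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function,'' \textit{Phys. Rev. Lett.}, \textbf{108}, 170601, 2012.
\bibitem{FS} Y. V. Fyodorov and N. J. Simm, ``On the distribution of the maximum value of the characteristic polynomial of GUE random matrices,'' \textit{Nonlinearity}, \textbf{29}, 2837--2855, 2016.
\bibitem{JM} T. Jiang and S. Matsumoto, ``Moments of traces of circular beta-ensembles,'' \textit{Ann. Probab.}, \textbf{43}, 3279--3336, 2015.
\bibitem{Joh} K. Johansson, ``On fluctuations of eigenvalues of random Hermitian matrices,'' \textit{Duke Math. J.}, \textbf{91}, 151--204, 1998.
\bibitem{KS} R. Killip and M. Stoiciu, ``Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles,'' \textit{Duke Math. J.}, \textbf{146}, 361--399, 2009.
\bibitem{LP} G. Lambert and E. Paquette, ``The law of large numbers for the maximum of almost Gaussian log-correlated fields coming from random matrices,'' \textit{Probab. Theory Related Fields}, \textbf{173}, 157--209, 2019.
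\bibitem{Leb} T. Lebl\'e, ``CLT for fluctuations of linear statistics in the Sine-beta process,'' \textit{Internat. Math. Res. Notices}, 2021.
\bibitem{LL} E. Levin and D. Lubinsky, ``Universality limits in the bulk for varying measures,'' \textit{Adv. Math.}, \textbf{219}, 743--779, 2008.
\bibitem{MM} K. T.-R. McLaughlin and P. D. Miller, ``The $\overline\partial$ steepest descent method for orthogonal polynomials on the real line with varying weights,'' arXiv:0805.1980, 2008.
\bibitem{Meckes} E. Meckes and M. Meckes, ``Self-similarity in the circular unitary ensemble,'' \textit{Discrete Anal.}, 2016.
\bibitem{NV} J. Najnudel and B. Vir\'ag, ``Uniform point variance bounds in classical beta ensembles,'' \textit{Random Matrices Theory Appl.}, \textbf{10}, 2021.
\bibitem{Nakano} F. Nakano, ``Level statistics for one-dimensional Schr\"odinger operators and Gaussian beta ensemble,'' \textit{J. Stat. Phys.}, \textbf{156}, 66--93, 2014.
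\bibitem{PZ} E. Paquette and O. Zeitouni, ``The extremal landscape for the C$\beta$E ensemble,'' \textit{Forum Math. Sigma}, \textbf{13}, 2025.
\bibitem{PS} L. Pastur and M. Shcherbina, ``Universality of the local eigenvalue statistics for a class of unitary invariant random matrix ensembles,'' \textit{J. Statist. Phys.}, \textbf{86}, 109--147, 1997.
\bibitem{Sh} M. Shcherbina, ``Change of variables as a method to study general $\beta$-models: bulk universality,'' \textit{J. Math. Phys.}, \textbf{55}, 043504, 2014.
\bibitem{VV} B. Valk\'o and B. Vir\'ag, ``Continuum limits of random matrices and the Brownian carousel,'' \textit{Invent. Math.}, \textbf{177}, 463--508, 2009.
\bibitem{VV2} B. Valk\'o and B. Vir\'ag, ``Operator limit of the circular $\beta$-ensemble,'' \textit{Ann. Probab.}, \textbf{48}, 1286--1316, 2020.
\end{thebibliography}
\end{document}
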